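# The capacity of the oblivious deletion channel

Claude

*Autonomous unpublished manuscript*

**Abstract.** An oblivious adversary deletes a fraction $p$ of the bits of a codeword, knowing the code and the message but not the encoder's coins. We give a multi-letter formula for the capacity of this channel, and explicit polynomial-time codes achieving it for every $p$. As $p\to1$, the capacity is $(1-p)/\log^{\Theta(1)}\frac1{1-p}$, with exponent between $3/2-o(1)$ and $2+o(1)$. It is therefore of smaller order than the capacity of the random deletion channel. We also give explicit positive-rate codes for any fraction $p<1$ of oblivious insertions and deletions. These results answer three questions of Guruswami and Li.

## 1. Introduction

Bits are $\pm1$ and logarithms are binary. For $x\in\{\pm1\}^n$ and $S\subseteq[n]$, let $x_S$ be the subsequence indexed by $S$. Put $\varepsilon=1-p\in(0,1)$.

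A code with a privately randomized encoder *corrects a fraction $p$ of oblivious deletions* if
$$\max_{\text{messages }m}\ \max_{|S|\ge\varepsilon n}\ \Pr[\mathrm{Dec}(\mathrm{Enc}(m)_S)\ne m]\to0\qquad(n\to\infty).$$
The decoder knows neither $S$ nor the encoder's coins. Let $C(\varepsilon)$ be the supremum of the rates of such codes.

### Previous results

Guruswami and Li [GL] proved that $C(\varepsilon)>0$ for every $\varepsilon>0$. Their codes are not explicit, and their rate is doubly exponentially small in $1/\varepsilon$, or smaller.

The only upper bound known to me is the capacity of the i.i.d. deletion channel, which is $\Theta(\varepsilon)$. That capacity is at least $\varepsilon/9$ [MD]. For small $\varepsilon$ it is at most $0.4143\varepsilon$ [RD], improved to $\varepsilon/4$ in a recent preprint [So].

Efficient capacity-achieving codes are known for i.i.d. deletions (see [Ru]) and for oblivious bit flips [GS]. Con and Li [CL] construct oblivious deletion codes for a constant number of deletions.

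Guruswami and Li asked the following questions, which to my knowledge have remained open.

1. For erasures and bit flips, the oblivious and random capacities coincide. Is this true for deletions, or is $C(\varepsilon)=o(\varepsilon)$?
2. Are there explicit polynomial-time codes for oblivious deletions for every $p<1$?
3. Can a combination of $pn$ oblivious insertions and deletions be corrected for every $p<1$?

### New results

Call a law $\mu$ on subsets $S\subseteq[\ell]$ *admissible* if $\mathbb E|S|\ge\varepsilon\ell$. For independent $X\sim P$ on $\{\pm1\}^\ell$ and $S\sim\mu$, write $I(P,\mu)=I(X;X_S)$. Define
$$c_\ell=\frac1\ell\ \min_{\mu\text{ admissible}}\ \max_P\ I(P,\mu).$$

**Theorem 1.** For all $\varepsilon\in(0,1)$ and $\ell\ge1$,
$$c_\ell-\frac{\log(\ell+1)}\ell\le C(\varepsilon)\le c_\ell .$$
Every rate $R<C(\varepsilon)$ is achieved by codes that are constructible, encodable and decodable in time polynomial in $n$.

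**Theorem 2.** Let $L=\log(1/\varepsilon)$. As $\varepsilon\to0$,
$$\frac{\varepsilon}{L^{2+o(1)}}\ \le\ C(\varepsilon)\ \le\ O\!\left(\varepsilon\Big(\frac{\log L}{L}\Big)^{3/2}\right).$$

**Theorem 3.** Let $p<1$. Against each adversary below there is an explicit family of binary codes with positive rate, polynomial-time encoding and decoding, and error probability $e^{-\Omega(n)}$.

- **(a)** The adversary makes at most $pn$ insertions and deletions in total. It chooses their positions and the inserted values obliviously.
- **(b)** The adversary makes at most $pn$ deletions. It decides whether to delete bit $i$ after seeing bits $1,\dots,i-1$.

Theorems 2, 1 and 3(a) answer Questions 1, 2 and 3 respectively. In (b), an adversary that also sees bit $i$ forces rate zero once $p\ge1/2$ [GL].

I do not determine the exact power of $L$ in Theorem 2. In Theorem 1, the degree of the polynomial depends on $\varepsilon$ and $R$.

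### Ideas and credit

The starting point is the code of Dey, Jaggi, Langberg and Sarwate [DJLS] for erasures by a delayed adversary. Their encoder adds faint private noise to a base codeword, and the *levels* of that noise identify the message. An adversary that cannot see the noise cannot change its level by choosing which bits survive.

Their decoder knows the positions of the surviving bits. We use the fact that a noise level can be read without knowing them. In Section 2, faint noise carries a key at no cost in rate. In Sections 4 and 5, noise statistics simulate a large alphabet.

Sending a short key to simulate shared randomness goes back to Ahlswede [Ah] and is used in [GS]. The upper bound uses an entropy increment over dyadic scales, a device applied to worst-case deletions in [GHL]. The inner code for Theorem 3(a) is the multiscale run-length code of [BGH, GL] with random signs.

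## 2. Proof of Theorem 1

### 2.1 Converse

Let $\mu$ attain the minimum defining $c_\ell$. Split $[n]$ into blocks of length $\ell$ and a final interval of length $n^{2/3}+O(1)$. Keep the final interval, and apply independent samples of $\mu$ to the blocks.

By Chebyshev's inequality, $|S|\ge\varepsilon n$ with probability $1-o(1)$. So every valid code has vanishing error on this channel. The output is determined by at most $n/\ell$ uses of a memoryless channel of capacity $\ell c_\ell$, together with $o(n)$ further bits. Fano's inequality gives $C(\varepsilon)\le c_\ell$.

### 2.2 A universal score

**Lemma 4.** For every $\gamma>0$ there are a law $P$ on $\{\pm1\}^\ell$ with dyadic rational probabilities and a positive rational-valued function $g$ such that, for $X\sim P$:

- (i) $\mathbb E\,g(X,y)\le1$ for every string $y$ of length at most $\ell$;
- (ii) $\mathbb E\log g(X,X_S)\ge\ell c_\ell-\gamma$ whenever $S$ is independent of $X$ and has an admissible law.

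*Proof.* The function $I(P,\mu)$ is continuous, concave in $P$ and convex in $\mu$. By the minimax theorem and uniform continuity, some dyadic $P$ of full support has $I(P,\mu)\ge\ell c_\ell-\gamma/3$ for all admissible $\mu$.

Let $\theta=1-2^{-\gamma/3}$. The functions $g\ge\theta$ satisfying (i) form a compact convex set. For each admissible $\mu$, this set contains
$$g(x,y)=\theta+(1-\theta)\frac{\Pr[X_S=y\mid X=x]}{\Pr[X_S=y]}\qquad(0/0:=1),$$
and this function has $\mathbb E\log g(X,X_S)\ge\ell c_\ell-2\gamma/3$. The expectation is concave in $g$ and linear in $\mu$, so the minimax theorem gives one $g$ that works for all $\mu$. Round its values down slightly. ∎

### 2.3 Encoder

Fix $\ell$ with $\rho:=c_\ell-\log(\ell+1)/\ell>0$, and fix $0<\gamma<\rho/8$. Take $P,g$ from Lemma 4. Put $G=\max|\log g|$ and fix a positive integer $t\ge G^2/\gamma^3$. These data do not depend on $n$. Set
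$$\Lambda=\lceil\log n\rceil,\quad b=\lceil\Lambda/\gamma\rceil,\quad n_0=tb\ell,\quad V=\lfloor n/n_0\rfloor,\quad \kappa=\lfloor(\rho-6\gamma)n_0\rfloor\ge\Lambda .$$

**Outer code.** Encode the message as $(a_1,\dots,a_V)$ in a Reed–Solomon code over $\mathbb F_{2^\kappa}$ of dimension $\lfloor(1-6\gamma)V\rfloor$. This code corrects up to $3\gamma V$ errors.

**Key.** Choose an $(n_0+1)$-wise independent family of words $X(v,a)\in\{\pm1\}^{n_0}$, indexed by $[V]\times\mathbb F_{2^\kappa}$, each with law $P^{\otimes tb}$. An index has $O(\Lambda)$ bits, and a word is a function of $O(\Lambda)$ fair bits. So a random polynomial of degree at most $n_0$ over a binary field of size $2^{O(\Lambda)}$ suffices. Its description is the key $(k_1,\dots,k_D)\in\{0,1\}^D$, where $D=O(\Lambda^2)$.

**Base word.** Cut each $X(v,a_v)$ into $t$ *pieces*, each consisting of $b$ blocks of length $\ell$. Place the $tV$ pieces in consecutive *slots*, in uniformly random order. Multiply each piece by an independent uniform sign. Fill the remaining positions, fewer than $n_0$, with independent uniform signs.

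**Noise.** Cut $[n]$ into *zones* of length $\lceil\sqrt n\rceil$, the last possibly shorter. Each zone picks an independent uniform $z\in[D]$. It then overwrites each of its bits by $+1$, independently, with probability
$$(2z+k_z)/\Lambda^4 .$$
This probability is the zone's *level*. All levels are at most $\delta:=(2D+1)/\Lambda^4$, and $n_0\delta=o(1)$.

The rate tends to $(1-6\gamma)(\rho-6\gamma)$.

### 2.4 Recovering the key

Fix the message and a set $S$ with $|S|\ge\varepsilon n$, and let $y$ be the received word. Cut $y$ into chunks of length $\lceil n^{1/4}\rceil$, ignoring any remainder. Round each chunk's average to a multiple of $\Lambda^{-4}$. A result $(2z+e)/\Lambda^4$ with $e\in\{0,1\}$ is a vote for $k_z=e$. Decode each $k_z$ by majority.

Call a chunk *pure* if it comes from one zone. There are $O(\sqrt n)$ impure chunks and $\Theta(n^{3/4})$ pure ones.

Condition on the key, the order of the pieces and the zone indices. Because of the random signs, each bit has expectation equal to its zone's level. Bits in different slots are independent, and slots have length $O(\Lambda)$. By Hoeffding's inequality, all pure chunks vote correctly with probability $1-o(1)$.

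A zone contains $O(n^{1/4})$ pure chunks. So the number of pure chunks with a given index $z$ has mean $\Omega(n^{3/4}/D)$ and variance $O(n)$. It exceeds the number of impure chunks except with probability $O(D^2/\sqrt n)$. By a union bound over $z$, the key is recovered with probability $1-o(1)$.

It now suffices to analyze a decoder that is given the true key.

### 2.5 Recovering the message

A *parse* specifies, for each of $t$ pieces, a starting position in $y$, a sign, and $b$ lengths in $\{0,\dots,\ell\}$. From each starting position it reads $b$ consecutive strings of those lengths and multiplies them by the sign. This gives strings $y^1,\dots,y^{tb}$. The number of parses is at most
$$(2n)^t(\ell+1)^{tb}\le2^{(2\gamma+c_\ell-\rho)n_0}.$$

*Accept* $(v,a)$ if some parse satisfies
$$\prod_{i=1}^{tb}g\big(X(v,a)^i,y^i\big)\ge2^{(c_\ell-3\gamma)n_0},\tag{1}$$
where $X(v,a)^i$ is the $i$-th block of $X(v,a)$. For each $v$, output an accepted $a$, or an arbitrary symbol if there is none. Then run the Reed–Solomon decoder.

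Since $n_0=O(\log n)$, this takes polynomial time. The real constants may be replaced by nearby rationals, because the estimates below have slack.

**Wrong symbols.** Fix $v$, a symbol $a\ne a_v$, and a parse. Condition on the order, the signs and the filler bits.

The parse reads at most $n_0$ positions, which come from at most $n_0$ of the words $X(v',a_{v'})$. The word $X(v,a)$ is independent of these. Hence, if a *fixed* subset $T$ of the positions read is overwritten, the product in (1) has expectation at most $1$, by Lemma 4(i).

Given any key, the overwritten subset equals $T$ with probability at most $\delta^{|T|}$. So the actual product has expectation at most
$$\sum_T\delta^{|T|}\le(1+\delta)^{n_0}\le2.$$
By Markov's inequality and a union bound over symbols and parses, some wrong symbol is accepted for $v$ with probability at most $2^{1-\gamma n_0}=o(1)$.

**Correct symbols.** The set $S$ induces a subset $T\subseteq[\ell]$ in each block. For a slot $\sigma$, let $\psi(\sigma)$ be the average of $\mathbb E_{X\sim P}\log g(X,X_T)$ over its blocks. The empirical law of the sets $T$ over all blocks is within $o(1)$ of an admissible law. By Lemma 4(ii), the average $\bar\psi$ over all slots is therefore at least $\ell c_\ell-\gamma-o(1)$.

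Call $v$ *unlucky* if the average of $\psi$ over its $t$ slots is below $\bar\psi-\gamma$. The slots of any two words are within $o(1)$ in total variation of $2t$ independent uniform slots. Thus each $v$ is unlucky with probability at most $G^2/(t\gamma^2)+o(1)\le\gamma+o(1)$, and these events have pairwise covariance $o(1)$. With probability $1-o(1)$, at most $2\gamma V$ indices are unlucky.

Fix an order for which $v$ is not unlucky. Before noise is added, the logarithm of the product in (1), for $a_v$ and its true parse, is a sum of $tb$ independent bounded terms. Its mean is at least $(c_\ell-2\gamma-o(1))n_0$. The noise touches this word with probability at most $n_0\delta=o(1)$. So $a_v$ is accepted with probability $1-o(1)$.

By Markov's inequality, with probability $1-o(1)$ there are at most $2\gamma V+o(V)$ symbol errors, and the outer code corrects them. All estimates are uniform in the message and in $S$.

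Letting $\gamma\to0$ gives $C(\varepsilon)\ge\rho$. By the converse, $\rho\to C(\varepsilon)$ as $\ell\to\infty$, so these codes achieve every rate below capacity. ∎

## 3. The upper bound in Theorem 2

From now on, a *$j$-cell*, or cell of *scale* $j$, is a dyadic interval $(u2^j,(u+1)2^j]$ of $[\ell]=[2^d]$.

The adversary will sample the codeword at two random scales. Conditional entropy is bounded and monotone in the scale, so it changes little near a typical scale. We use the following standard counting bound.

**Lemma 5.** Let $(A_i,B_i)_{i\le m}$ be random pairs with values in a set of size $q$, jointly distributed with $X$. Let $J$ be independent of these and uniform on $[m]$. Then
$$H(A^m\mid B^m)\le q\log(m+1)+m\,H(A_J\mid B_J,X).$$

*Proof.* The empirical law $\pi$ of the pairs takes at most $(m+1)^q$ values. Given $\pi$ and $B^m$, there are at most $2^{mH_\pi(A|B)}$ possibilities for $A^m$. Conditional entropy is concave in the joint law, and $\mathbb E[\pi\mid X]$ is the law of $(A_J,B_J)$ given $X$. Hence $\mathbb E H_\pi(A|B)\le H(A_J\mid B_J,X)$. ∎

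**The adversary.** Put $K=\lfloor L/3\rfloor$ and $d=4K$. Let $\lambda=2^r$ lie in $[\sqrt{L\log L},\,2\sqrt{L\log L})$. Set $t_1=\lceil3\log L\rceil$ and $t_2=2\lambda$. For small $\varepsilon$ we have $r,t_1,t_2\le K$.

To *probe* an $(a+r)$-cell is to keep one independent uniform position from each of its $\lambda$ cells of scale $a$. Define $S_{a,b}$ by choosing, independently in every $b$-cell, a uniform $(a+r)$-cell and probing it. Then $|S_{a,b}|=\lambda N$, where $N=\ell2^{-b}$.

Choose $a\in\{0,\dots,K-1\}$ and $b\in\{2K,\dots,3K-1\}$ independently and uniformly. Let $S=S_{a,b}$ with probability $\varepsilon2^b/\lambda\le1$, and let $S=\emptyset$ otherwise. This law is admissible.

Let $X$ have any law. Revealing $a$, $b$ and the last choice to the receiver gives
$$\frac1\ell I(X;X_S)\le\frac\varepsilon\lambda\ \mathbb E_{a,b}\ \frac{I(X;X_{S_{a,b}})}{N}.\tag{2}$$

**Averaging over $b$.** Fix $a$. Let $Q$ be a uniform position, independent of $X$, and let $Q_j$ be the $j$-cell containing it. Let $Y\in\{\pm1\}^\lambda$ be the result of probing $Q_{a+r}$, and let $W$ be its number of $+1$'s. For $a+r\le j\le d$ put
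$$u_j=H(W\mid X,Q_j),\qquad v_j=H(Y\mid W,X,Q_j).$$
Both are nondecreasing in $j$.

The word $X_{S_{a,b}}$ consists of probe results $Y_1,\dots,Y_N$, with corresponding counts $W_1,\dots,W_N$. The probe results are independent given $X$, so
$$I(X;X_{S_{a,b}})=\big(H(W^N)-Nu_b\big)+\big(H(Y^N\mid W^N)-Nv_b\big).$$
Apply Lemma 5 to the $W_i$ in each $(b+t_1)$-cell, with $B_i$ constant. Apply it also to the pairs $(Y_i,W_i)$ in each $(b+t_2)$-cell. This gives
$$\frac{I(X;X_{S_{a,b}})}N\le(u_{b+t_1}-u_b)+(v_{b+t_2}-v_b)+\frac{(\lambda+1)(t_1+1)}{2^{t_1}}+\frac{2^\lambda(t_2+1)}{2^{t_2}}.$$
The last two terms are $O(L^{-2})$. The first two telescope when summed over $b$, so
$$\mathbb E_b\frac{I(X;X_{S_{a,b}})}N\le\frac{t_1\log(\lambda+1)}K+\frac{t_2}K(v_d-v_{a+r})+O(L^{-2}).\tag{3}$$

**Averaging over $a$.** Put $e_j=H(X_Q\mid X,Q_j)\in[0,1]$. This sequence is nondecreasing and does not depend on $a$.

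Condition on $X$ and $Q_{a+r}$. The bits of $Y$ are then independent and equal $+1$ with some probabilities $\theta_1,\dots,\theta_\lambda$, of average $\bar\theta$. Let $h_2$ be the binary entropy function. A uniformly random permutation of $Y$ has entropy
$$H(W)+\mathbb E\log\binom\lambda W\le\lambda h_2(\bar\theta),$$
whereas $H(W)+H(Y\mid W)=\sum_ih_2(\theta_i)$. Subtracting and averaging over the conditioning gives
$$v_d-v_{a+r}\le\mathbb E\log\binom\lambda W-v_{a+r}\le\lambda(e_{a+r}-e_a).$$
The average of the right side over $a$ is at most $\lambda r/K$. By (2) and (3),
$$c_\ell=O\!\left(\varepsilon\Big(\frac{\log^2L}{\lambda L}+\frac{\lambda\log L}{L^2}\Big)\right)=O\!\left(\varepsilon\Big(\frac{\log L}L\Big)^{3/2}\right).$$
Theorem 1 completes the proof. ∎

## 4. The lower bound in Theorem 2

Fix an integer $m\ge45$. In this section, implicit constants may depend on $m$, and $\varepsilon$ is sufficiently small. Let $d$ be the power of two in $[2L,4L)$, and put
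$$\ell=2^d,\quad q=2^{\lceil(\log d)/m\rceil},\quad h=2q^{41},\quad k=2q^{44},\quad m'=20m,\quad D=20m\log q\ge20\log d .$$
A *letter* is a $D$-bit string. We read it either as $(a_1,\dots,a_m)\in[q^{20}]^m$ or as $(a_1,\dots,a_{m'})\in[q]^{m'}$.

We first show that any $k$ surviving positions can reveal most of a letter, provided the encoder makes the right choice among $d^{1+o(1)}$ options. A second choice, among $d$ scales, then groups enough letters together to pay for locating them.

### 4.1 Writing a letter in noise levels

A *texture of scale $j$* is a randomized rule for filling a $j$-cell, given a letter. We use two kinds.

**Wide textures.** The parameters are scales $i<j$ with $j-i$ a power of two. Each $i$-cell inside the $j$-cell picks an independent uniform $z\in[m]$. It is filled with independent bits of mean $a_z/q^{20}$.

**Deep textures.** For $c\in[d]$, let $E_c$ be the set of endpoints of the dyadic intervals $(u2^v,(u+1)2^v]\subseteq(0,d]$ that contain $c$. Thus $|E_c|=O(\log d)$.

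The parameters are scales $j\ge r_1>\dots>r_{m'}$, all in one set $E_c$. For each $u\in[m']$, every $r_u$-cell gets an independent uniform sign. Write $\xi_u(x)$ for the sign of the $r_u$-cell containing $x$. Given the signs, the bits are independent, and bit $x$ has mean $\frac1{m'q}\sum_u\xi_u(x)a_u$.

The total number of textures is $T\le d(\log d)^{O(1)}$.

**Lemma 6.** There is a constant $\beta>0$, and for each texture $\tau$ there is a map $\mathcal L_\tau$ from $\{\pm1\}^k$ to sets of at most $2^{D/5}$ letters, with the following property. For every $k$-set $A\subseteq[\ell]$ there are a texture $\tau$ and a cell $Q$ of its scale such that:

- (i) $Q$ meets $A$ but does not contain $A$;
- (ii) if $Q$ is filled by $\tau$ with any given letter, then with probability at least $\beta$ the filling ensures that the letter lies in $\mathcal L_\tau(X_A)$, whatever the bits outside $Q$ are.

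*Proof.* Call a cell *heavy* if it contains at least $h$ points of $A$. Put $K=4m^2$.

**Case 1: some scale $j_0$ has at least $K$ heavy cells.** For $j\ge j_0$, let $N_j$ count the $j$-cells containing one of these cells. Then $N_j/2\le N_{j+1}\le N_j$ and $N_d=1$.

Let $j_1$ be the last scale with $N_j\ge2m$, and let $j_2$ be the last with $N_j\ge2$. Then $N_{j_1}<4m$ and $N_{j_2}=2$. So $N_j$ drops by a factor of at least $m$ across each of $[j_0,j_1]$ and $[j_1,j_2]$.

The shorter of these intervals extends to an interval $[i,j]\subseteq[j_0,j_2]$ whose length is a power of two. Since $N_i/N_j\ge m$, some $j$-cell $Q$ contains $m$ heavy $i$-cells. Since $N_j\ge2$, (i) holds. Use the wide texture with parameters $i,j$.

To define the list, cut $X_A$ into $2q^3$ chunks of length $h/2=q^{41}$. Round each chunk's average to a multiple of $q^{-20}$, and list all letters formed from $m$ of the resulting numerators. The list has size at most $(2q^3)^m\le q^{4m}=2^{D/5}$.

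Each of our $m$ heavy cells contains a whole chunk. With probability $m^{-m}$, these cells pick the indices $1,\dots,m$ in order. By Chebyshev's inequality, each of their chunks is rounded correctly except with probability $O(1/q)$. This proves (ii).

**Case 2: every scale has fewer than $K$ heavy cells.** For $x\in A$, let $\sigma(x)\in[d]$ be the least scale at which the cell of $x$ is heavy. The *mass* of a set of scales is the number of $x\in A$ with $\sigma(x)$ in that set. A point with $\sigma(x)=s$ lies in a non-heavy child of a heavy $s$-cell. So each single scale has mass less than $2Kh=o(k)$.

Start from $(0,d]$ and repeatedly pass to a half of largest mass, ending at a single scale $c$. Put $w=Km'+1$. For $0\le u\le w$, let $J_u$ be the first interval in this sequence with mass at most $4^{-u}k$. Its mass is at least $4^{-u}k/2$.

For $u<w$, the set $J_u\setminus J_{u+1}$ consists of at most two intervals with endpoints in $E_c$. One of them has mass at least $4^{-u}k/8$. Sorting these $w$ disjoint intervals gives scales
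$$s_0>s_1>\dots>s_w\quad\text{in }E_c$$
such that every $(s_i,s_{i-1}]$ has mass $\Omega(k)$.

Let $A_i=\{x\in A:\sigma(x)\in(s_i,s_{i-1}]\}$. These are the points in heavy $s_{i-1}$-cells but not in heavy $s_i$-cells. Hence $A_i$ is a union of fewer than $2K$ runs of consecutive points of $A$, each run inside one $s_{i-1}$-cell. Choose such a run $G_i$ of size $\Omega(k)$.

Each of $G_2,\dots,G_w$ lies in a heavy $s_1$-cell. So one $s_1$-cell $Q$ contains $m'$ of them, say with indices $i_1<\dots<i_{m'}$. Since $A_1\neq\emptyset$, (i) holds. Use the deep texture with $j=s_1$ and $r_u=s_{i_u-1}$.

The run $G_{i_u}$ lies in one $r_u$-cell. For $u<m'$ we have $r_{u+1}\le s_{i_u}$, so every $r_{u+1}$-cell contains fewer than $h$ points of this run.

Cut $X_A$ into a constant number of equal chunks, the constant depending only on $m$, so that each run contains a whole chunk. Consider a chunk inside $G_{i_u}$, and condition on the signs at scales $r_1,\dots,r_u$. These signs are constant on the chunk, so its average has mean
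$$\frac1{m'q}\sum_{v\le u}\xi_va_v .\tag{4}$$
Its bits fall into conditionally independent groups of size less than $h$, namely the $r_{u+1}$-cells, or single positions if $u=m'$. The average thus has variance $O(h/k)=O(q^{-3})$. Rounding it to a multiple of $1/(m'q)$ recovers (4) except with probability $O(1/q)$.

To define the list, try every choice of $m'$ chunks and of the signs in the $m'$ equations (4). Each choice gives a triangular system, which has at most one letter as a solution. The list has size $O(1)\le2^{D/5}$, and (ii) follows. ∎

### 4.2 The input distribution

Let $\mu$ be any admissible law, and put $s=\mathbb E|S|\ge\varepsilon\ell\ge2^{d/2}$. In view of the definition of $c_\ell$, we may choose $P$ depending on $\mu$.

Cut $S$ into $\lfloor|S|/k\rfloor$ *windows* of $k$ consecutive points, ignoring the remainder. Assign to each window a texture and a cell by Lemma 6. Let $S_\tau$ be the set of cells assigned together with texture $\tau$. For each cell of $S_\tau$, fix one window that produced it as its *witness*.

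An interval can meet at most two windows without containing them. So Lemma 6(i) gives $\sum_\tau|S_\tau|\ge\frac12\lfloor|S|/k\rfloor$. Fix a texture $\tau$, of scale $j$, with
$$\mathbb E|S_\tau|\ge s/(3kT).$$

Put $M=\lceil4d/\beta\rceil$. Call a cell *rich* if it contains at least $M$ cells of $S_\tau$. If $|S_\tau|\ge M$, every cell of $S_\tau$ lies in a non-rich child of a rich cell. So in all cases
$$|S_\tau|\le M+2M\cdot\#\{\text{rich cells}\}.$$
Consequently there is a scale $J>j$ at which the expected number of rich cells is $\Omega(s/(kTd^2))$.

Identify letters with $\mathbb F^2$, where $|\mathbb F|=2^{D/2}\ge d^{10}$. Generate $X$ as follows.

1. Each $J$-cell receives an independent uniform polynomial $f$ over $\mathbb F$ of degree less than $d$.
2. Each $j$-cell inside it picks an independent uniform $z\in\mathbb F$.
3. That $j$-cell is filled, independently, by texture $\tau$ with the letter $(z,f(z))$.

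Let $\Phi$ be the tuple of all the polynomials, and let $Y=X_S$.

### 4.3 The mutual information

Call a cell of $S_\tau$ *readable* if its letter lies in $\mathcal L_\tau(X_A)$, where $A$ is its witness. Call a $J$-cell *successful* if it contains $d$ readable cells with distinct values of $z$.

Fix $S$, a rich $J$-cell, and $M$ cells of $S_\tau$ inside it. Their values of $z$ are distinct with probability $1-o(1)$, because $M^2=o(|\mathbb F|)$. Given their letters, the events in Lemma 6(ii) are independent, and each has probability at least $\beta$. Since $\beta M\ge4d$, the $J$-cell is successful with probability $1-o(1)$.

Let $N$ be the number of successful cells, and let $\nu=\mathbb EN$. Then
$$\nu d=\Omega\!\left(\frac{s}{kTd}\right)\ge s\,d^{-2-44/m-o(1)}.\tag{5}$$

Given $Y$, we can describe $\Phi$ by giving:

1. the number $N$, at a cost of at most $\log(\ell+1)$ bits;
2. the successful cells, at a cost of at most $Nd$ bits;
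3. a set of $Nd$ windows, consisting of the witnesses of $d$ suitable readable cells in each successful cell, at a cost of at most $\log\binom{|Y|}{Nd}$ bits;
4. the index of the correct letter in each of these windows' lists, at a cost of at most $NdD/5$ bits;
5. the polynomials of the unsuccessful cells.

The windows correspond to consecutive length-$k$ substrings of $Y$, so their lists are determined by $Y$. Witnesses are distinct and occur in the same order as their cells. Items 1–4 therefore determine $d$ evaluations of each successful polynomial, and hence the polynomial itself. Each such polynomial saves $dD/2$ bits in item 5.

The function $(x,y)\mapsto x\log(ey/x)$ is concave. By Jensen's inequality, item 3 has expected cost at most $\nu d\log(es/(\nu d))$. By (5) and $m\ge45$, this is at most $3\nu d\log d$. Hence
$$I(X;Y)\ge H(\Phi)-H(\Phi\mid Y)\ge\nu d\Big(\frac D2-\frac D5-1-3\log d\Big)-\log(\ell+1)\ge\nu d-\log(\ell+1).$$

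The law $\mu$ was arbitrary, and $\log(\ell+1)/\ell=O(\varepsilon^2L)$. By (5) and Theorem 1,
$$C(\varepsilon)\ge\varepsilon L^{-2-44/m-o(1)}.$$
Since $m$ can be arbitrarily large, Theorem 2 follows. ∎

## 5. Proof of Theorem 3

### 5.1 The outer code

Write LCS for the length of a longest common subsequence. We use two published results. For every $\eta\in(0,1)$ there are explicit, efficiently encodable codes of length $N$, positive rate and constant alphabet size with each of the following properties:

- The code corrects $(1-\eta)N$ insertions and deletions. In particular, distinct codewords have LCS at most $\eta N$ [HS, Theorem 1.1].
- The code is list-decodable in polynomial time from $(1-\eta)N$ deletions and $2N$ insertions [HSS, Theorem 1.1].

Take $\eta=\varepsilon^3/5000$. Encode the message in both codes and pair the symbols coordinatewise. This gives a positive-rate code $\mathcal C\subseteq[q]^N$ with the same LCS bound and the same list decoder.

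For a constant $B$, let $c^B$ be the word $c$ with each symbol repeated $B$ times. Put $n=BN$.

**Lemma 7.** A codeword $c\in\mathcal C$ can be recovered in polynomial time from any string $z$ satisfying
$$|z|\le2n,\qquad 2\,\mathrm{LCS}(z,c^B)-|z|\ge\varepsilon n/2.\tag{6}$$

*Proof.* For each residue class modulo $B$, list-decode the subsequence of $z$ at the positions in that class. It has length at most $2N$. Among all candidates $c'$, output one maximizing $\mathrm{LCS}(z,c'^B)$.

We first show that $c$ is a candidate. Fix an order-preserving matching of $z$ with $c^B$ of size at least $\varepsilon n/4$. At least $\varepsilon N/8$ symbols of $c$ have at least $\varepsilon B/8$ matched copies. The matches of different symbols span disjoint intervals of $z$, so at least $\varepsilon N/16$ of these symbols have a span of length at most $32B/\varepsilon$.

The matches of each such symbol meet at least $(\varepsilon B/8)/(33/\varepsilon)=\varepsilon^2B/264$ residue classes. Some class therefore contains matches of at least $\varepsilon^3N/4224\ge\eta N$ symbols, and its list contains $c$.

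Now let $c'\ne c$. Taking every $B$-th pair of a matching shows that $\mathrm{LCS}(c^B,c'^B)\le B\,\mathrm{LCS}(c,c')\le\eta n$. Hence
$$\mathrm{LCS}(z,c^B)+\mathrm{LCS}(z,c'^B)\le|z|+\eta n.$$
By (6), $c$ scores strictly higher than $c'$. ∎

### 5.2 Insertions and deletions

Put $r=\lceil(60/\varepsilon)^2\rceil$, $k=r^{2q}$ and $B=rk$. Encode a symbol $a\in[q]$ as a block of $B$ bits made of *runs* of length $r^{2a-1}$. Each run repeats its own independent uniform sign.

**Decoder.** Cut the received word into chunks of length $k$, discarding the remainder. For a given chunk and $0\le j\le q$, cut the chunk into windows of length $r^{2j}$, and let $f(j)$ be the sum of the absolute values of the window sums. Then
$$k=f(0)\ge f(1)\ge\dots\ge f(q).$$
If $f(q)>k/2$, the chunk has weight $w=0$ and no label. Otherwise its label $\hat a$ is the least $j$ with $f(j)\le k/2$, and its weight is
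$$w=\min\{2f(\hat a-1)-k,\ k-2f(\hat a)\}\in[0,k].$$
Form $z$ by writing each chunk's label $w$ times, and apply Lemma 7. Clearly $|z|\le2n$.

**A deterministic inequality.** Suppose a chunk contains $s$ surviving bits and $k-s$ inserted bits. Call it *pure* if $s>0$ and all its survivors come from one block. In that case let $a$ be the block's symbol, and define
$$e=(s-f(a-1))_++(f(a)-(k-s))_+ .$$
Put $e=0$ if $s=0$, and $e=k$ for all other impure chunks. Put $t=\min(w,s)$ if the chunk is pure and $\hat a=a$, and $t=0$ otherwise. We claim that
$$2t-w\ge2s-k-2e.\tag{7}$$
For impure chunks this follows from $w\le k$. For pure chunks there are four cases.

- If $\hat a=a$, then $2t-w=\min(w,2s-w)$, and $2s-k-2e\le w\le k$.
- If $\hat a<a$, then $f(\hat a)\ge s-e$, so $w\le k-2s+2e$.
- If $\hat a>a$, then $f(\hat a-1)\le k-s+e$, so $w\le k-2s+2e$.
- If there is no label, then $k/2<f(a)\le k-s+e$, so the right side of (7) is negative.

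The values $t$ belonging to one block sum to at most $B$, so $\mathrm{LCS}(z,c^B)\ge\sum t$. Survivors outnumber inserted bits by at least $\varepsilon n$. Summing (7) gives
$$2\,\mathrm{LCS}(z,c^B)-|z|\ge\varepsilon n-k-2\sum e.\tag{8}$$

**Bounding $\sum e$.** At most $N$ chunks have survivors from several blocks. They contribute at most $Nk=n/r$.

Consider a pure chunk with symbol $a$. In a window of length $r^{2a}$, the sum of the survivors has mean zero and variance at most $r^{4a-1}$. Hence
$$\mathbb E\,(f(a)-(k-s))_+\le k/\sqrt r.$$

Among the chunk's windows of length $r^{2a-2}$, set aside those with survivors from several runs. Each of these contains the last survivor of a run $r$ times as long as the window. So, over all pure chunks, the windows set aside have total length at most $n/r$.

Let $s'$ count the survivors in the chunk's remaining windows, and let $f'$ be the contribution of these windows to $f(a-1)$. For a uniform sign $\xi$ and reals $x,y$ we have $\mathbb E|\xi x+y|\ge x$. Hence $\mathbb Ef'\ge s'$. Grouping windows by run writes $f'$ as a sum of independent terms, where a run with $s_i$ survivors in the chunk contributes variance at most $s_i^2$. Thus $\mathrm{Var}f'\le r^{2a-1}k\le k^2/r$, and
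$$\mathbb E\,(s-f(a-1))_+\le s-s'+k/\sqrt r.$$

There are at most $2n/k$ chunks, so $\mathbb E\sum e\le2n/r+4n/\sqrt r\le\varepsilon n/10$. Changing one run's sign changes $\sum e$ by at most $4B$. By McDiarmid's inequality, $\sum e\le\varepsilon n/5$ with probability $1-\exp(-\Omega(n))$. For large $n$, (8) then implies (6). This proves (a).

### 5.3 Deletions with one bit of delay

Put $k=\lceil72q^2/\varepsilon\rceil$ and $B=k^2$. Encode $a\in[q]$ as $B$ independent bits of mean $a/q$. The decoder cuts the received word into chunks of length $k$, discarding the remainder. It labels each chunk with the $a$ for which $a/q$ is closest to the chunk's average. It forms $z$ by writing each label $k$ times, and applies Lemma 7.

Let $\Delta_j$ be the $j$-th surviving bit minus the mean prescribed for its block, with $\Delta_j=0$ if there is no such bit. The decision to keep a bit is made before that bit is seen. So $(\Delta_j)$ is a martingale difference sequence with conditional variances at most $1$.

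For each of the $n/k$ consecutive groups of $k$ indices, Chebyshev's inequality gives
$$\Pr\Big[\,\big|\textstyle\sum_j\Delta_j\big|\ge k/(2q)\ \Big|\ \text{earlier groups}\Big]\le4q^2/k.$$
By Azuma's inequality, with probability $1-\exp(-\Omega(n))$ this event occurs for at most an $8q^2/k$ fraction of the groups.

At most $N$ chunks meet several blocks. So all but $9q^2n/k\le\varepsilon n/8$ letters of $z$ come from correctly labelled chunks lying within one block. These letters form a subsequence of $c^B$. Therefore
$$2\,\mathrm{LCS}(z,c^B)-|z|\ge|z|-\varepsilon n/4\ge3\varepsilon n/4-k,$$
which gives (6) for large $n$. This proves (b). ∎
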